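\documentclass[oneside,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{axiom}{Axiom}
\newtheorem*{altaxiom}{Axiom 4$'$}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\CPM}{\mathbf{CPM}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
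\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Local tomography and the complex numbers]{Local tomography and the complex numbers\\[1.5ex]\footnotesize Axioms for finite-dimensional quantum theory and\\ a classification of the continuously reversible theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive complex Hilbert spaces from the way that systems compose. A finite-dimensional, locally tomographic probabilistic theory with unrestricted states and effects is complex quantum theory as soon as every automorphism has a square root, or as soon as two copies of any system can be exchanged continuously. No dagger, direct sum, purification or subspace axiom is assumed. The same method determines the state spaces of all finite-dimensional theories that satisfy local tomography and continuous reversibility, a problem that Masanes, M\"uller, P\'erez-Garc\'ia and Augusiak solved for Euclidean balls.
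\end{abstract}
\maketitle

\section{Introduction}

Several categories of Hilbert spaces now have axiomatic descriptions that make no mention of analysis~\cite{HK,HKS,LT}. Di~Meglio and Heunen~\cite{DH} gave one for finite-dimensional Hilbert spaces, the setting of quantum information theory. These descriptions begin with a dagger and a direct sum, which supply inner products and superpositions in advance, and they admit real as well as complex scalars. Behind them lies an older question: why should physical systems be described by complex Hilbert spaces at all?

Since the work of Hardy~\cite{Hardy}, this question is usually asked about \emph{probabilistic theories}, in which the scalars are probabilities and the states of a system may form any finite-dimensional convex set. Two of Hardy's axioms concern only composition and dynamics. \emph{Local tomography} says that a composite system can be examined one part at a time; it corresponds to the monoidal separator axiom of~\cite{DH}. \emph{Continuous reversibility} says that any pure state can be carried to any other by a continuous reversible evolution. The known derivations of quantum theory use further axioms that control the shape of the state spaces, such as a subspace axiom~\cite{Hardy,DB,MM}, a unit of information~\cite{MMAP}, purification~\cite{CDP,SSC,Tull}, or a Jordan structure~\cite{BW}. Masanes, M\"uller, P\'erez-Garc\'ia and Augusiak~\cite{MMPA} took up the problem of what the two axioms allow by themselves (see also~\cite{Muller}). They solved it for pairs of systems whose states form Euclidean balls. Related results cover many qubits~\cite{TMSM} and many balls~\cite{KM}. To our knowledge, the problem has remained open for general state spaces.

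The obstacle is that compact groups and their orbits are too plentiful to inspect one by one. Our first step is to replace the compact group of reversible evolutions of a system $A$ by the larger group of \emph{filters}, which need not preserve normalisation and need not belong to the theory. In every finite-dimensional locally tomographic theory, the Lie algebras $\fl_A$ of these groups satisfy
\[
  \fl_A\otimes 1+1\otimes\fl_B\;\subseteq\;\fl_{A\otimes B}\;\subseteq\;\fl_A\otimes\fl_B.
\]
The second inclusion is a general form of the first-order constraints on generators in~\cite{TMSM,MMPA}. The Lie algebra of a cone also plays the central role in Connes's characterisation of von Neumann algebras~\cite{Connes}, where a complex structure on it is postulated.

The second step exploits the fact that a tensor product of Lie algebras is rarely closed under brackets. The part of $\fl_A$ involved in interactions must be closed under multiplication once it is complexified, and so consists of matrix algebras. Positivity then forces these to occur in complex conjugate pairs. This is where complex Hilbert spaces appear. That composability can turn a Lie bracket into an associative product was observed by Grgin and Petersen~\cite{GP} and Kapustin~\cite{Kapustin}, who assume that observables form a Lie algebra and generate the dynamics. No such assumption is made here.

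Two theorems result, both stated in Section~\ref{sec:axioms}. Theorem~\ref{thm:main} characterises complex quantum theory by the usual background assumptions together with one algebraic axiom: every automorphism has a square root. Square roots have been used before to separate complex from real amplitudes~\cite{Aaronson,PV} and to build quantum gates from classical ones~\cite{CHKS}; here they produce the amplitudes themselves. Theorem~\ref{thm:class} solves the classification problem above. Local tomography and continuous reversibility allow only independent copies of complex quantum theory, together with an inert part that never becomes entangled. The proofs are arranged as follows:
\begin{itemize}
\item Section~\ref{sec:linear} represents a theory on real vector spaces;
\item Section~\ref{sec:filters} proves the two inclusions and shows that $\fl_A$ is reductive;
\item Section~\ref{sec:complex} extracts the complex Hilbert spaces;
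\item Section~\ref{sec:pure} finds the pure states and proves Theorem~\ref{thm:class};
\item Section~\ref{sec:cpm} rules out multiple copies of quantum theory and proves Theorem~\ref{thm:main}.
\end{itemize}

Throughout, any finite number of systems may be composed. The theorem of~\cite{MMPA} about balls needs only a single pair of systems, and we do not know whether our classification has such a two-system version.

\section{Axioms}
\label{sec:axioms}

A \emph{probabilistic theory} is an essentially small symmetric monoidal category $(\T,\otimes,I)$ whose hom-sets are commutative monoids, such that composition and $\otimes$ preserve finite sums in each argument, no identity morphism is zero, and the semiring $\T(I,I)$ of scalars is $\R_+$. An \emph{equivalence} of theories is a symmetric monoidal equivalence that preserves sums. Morphisms $I\to A$ are \emph{states} and morphisms $A\to I$ are \emph{effects}. Nothing is normalised. A theory presented by subnormalised processes is brought into this form by allowing all nonnegative linear combinations of them.

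The reference to $\R_+$ can be removed. By~\cite[Appendix~A.1]{DH}, a partially ordered strict semifield is isomorphic to $\R_+$ exactly when $1+1\neq1$ and each decreasing sequence $b_n$ has an infimum satisfying $\inf(1+b_n)=1+\inf b_n$. Axioms~1--4 below are purely algebraic.

For a finite-dimensional complex Hilbert space $H$, let $\Herm(H)$ be the real vector space of self-adjoint operators on $H$. We identify $\Herm(H)\otimes\Herm(K)$ with $\Herm(H\otimes K)$. For a linear map $k\colon H\to K$, put $\Ad(k)x=kxk^\dagger$. \emph{Quantum theory} is the probabilistic theory $\CPM$ whose objects are the non-zero finite-dimensional complex Hilbert spaces and whose morphisms are the completely positive maps, that is, the finite sums of maps $\Ad(k)$.

\begin{theorem}
\label{thm:main}
For a probabilistic theory $\T$, the following are equivalent:
\begin{enumerate}
\item $\T$ is equivalent to a full monoidal subcategory of $\CPM$;
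\item $\T$ satisfies Axioms~1, 2, 3 and 4;
\item $\T$ satisfies Axioms~1, 2, 3 and 4$'$.
\end{enumerate}
\end{theorem}

The only freedom left is thus the multiplicatively closed set of dimensions that occur. A theory made of qubits, for instance, has only the powers of two.

\subsection{Familiar axioms}
The first three axioms are standard in the study of probabilistic theories, and they clearly hold in every full monoidal subcategory of $\CPM$.

\begin{axiom}[Local tomography]
The unit $I$ is a monoidal separator of both $\T$ and $\T^{\mathrm{op}}$.
\end{axiom}

That is, $f=g$ whenever $f(x\otimes y)=g(x\otimes y)$ for all states $x$ and $y$, and also whenever $(d\otimes e)f=(d\otimes e)g$ for all effects $d$ and $e$.

\begin{axiom}[Finiteness]
The states of each object are separated by finitely many effects.
\end{axiom}

The formal differences of states of $A$ then form a finite-dimensional real vector space $V_A$. Proposition~\ref{prop:linear} shows that $V_{A\otimes B}\cong V_A\otimes V_B$.

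\begin{axiom}[No restriction]
Every additive map $\T(I,A)\to\T(I,I)$ is composition with an effect, and every additive map $\T(A,I)\to\T(I,I)$ is composition with a state.
\end{axiom}

\subsection{Square root axiom}
Classical probability theory, whose morphisms are matrices with nonnegative entries, satisfies Axioms~1--3. It fails the next axiom because the negation of a bit has no square root.

\begin{axiom}[Square roots]
Every automorphism is of the form $r\circ r$.
\end{axiom}

We apply this axiom only to the symmetry $\sigma_A\colon A\otimes A\to A\otimes A$ and its iterated square roots, and it has a topological alternative. An automorphism $g$ is \emph{reachable} if there are automorphisms $g_\tau$, for $\tau\in[0,1]$, such that $g_0=1$, $g_1=g$, and $\tau\mapsto eg_\tau x$ is continuous for each state $x$ and effect $e$.

\begin{altaxiom}[Continuous exchange]
Every symmetry $\sigma_A$ is reachable.
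\end{altaxiom}

\begin{lemma}
\label{lem:sound}
Every full monoidal subcategory of $\CPM$ satisfies Axioms~4 and~4$'$.
\end{lemma}

\begin{proof}
If $\sum_i\Ad(k_i)$ has inverse $\sum_j\Ad(l_j)$, then every vector is an eigenvector of every $l_jk_i$. So these products are scalars, and one of them is non-zero. Hence the $k_i$ are multiples of one invertible operator. The automorphism is therefore $\Ad(\exp a)$ for some $a$. It is the square of $\Ad(\exp(a/2))$, and is reached by $\Ad(\exp \tau a)$.
\end{proof}

Axiom~3 cannot be omitted from Theorem~\ref{thm:main}. Take pairs $(H,H')$ of Hilbert spaces as objects, and sums of maps $\Ad(k\otimes k')$ as morphisms. This theory satisfies Axioms~1 and~2, and the proof above gives Axioms~4 and~4$'$. Its states and effects are the separable operators, so it fails Axiom~3.

\subsection{Reversibility axiom}
A cone in a finite-dimensional real vector space is \emph{proper} if it is closed, convex and spanning, and contains no line. A non-zero element is \emph{pure} if it lies on an extreme ray. Each element of a proper cone is a finite sum of pure ones.

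\begin{axiom}[Continuous reversibility]
The states of each object $A$ form a closed subset of $V_A$, and for all pure states $x$ and $y$ of $A$ there is a reachable automorphism $g$ with $gx=y$.
\end{axiom}

The customary formulation~\cite{Hardy,MMPA} also asks the automorphisms to preserve normalisation, which we do not need.

\begin{theorem}
\label{thm:class}
Let $\T$ be a probabilistic theory satisfying Axioms~1, 2 and~5. There is a set $S$, and for each object $A$ a linear isomorphism
\[
  V_A\cong N_A\otimes\bigotimes_{s\in S}\Herm(H_A^s),
\]
with the following properties.
\begin{enumerate}
\item $N_A$ is a real vector space with a proper cone $D_A$, and the $H_A^s$ are complex Hilbert spaces, all but finitely many equal to $\C$.
\item The pure states of $A_1\otimes\dots\otimes A_k$ are exactly the vectors
\[
  n_1\otimes\dots\otimes n_k\otimes\bigotimes_{s\in S}\psi_s\psi_s^\dagger,
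\]
where $n_j$ is pure in $D_{A_j}$ and $\psi_s$ is a non-zero vector in $H_{A_1}^s\otimes\dots\otimes H_{A_k}^s$.
\item A connected group of linear automorphisms of $D_A$ acts transitively on its pure elements.
\end{enumerate}
If $\T$ also satisfies Axiom~3, then $S$ may be taken to have at most one element.
\end{theorem}

Every possibility allowed by this theorem occurs.

\begin{example}
Fix a set $S$ and a set of proper cones with property~(3). Let an object be a finite list of these cones together with a family $(H^s)_{s\in S}$ as in~(1). Compose objects by concatenating the lists and tensoring the Hilbert spaces. Give each object the cone generated by the vectors in~(2), and take as morphisms the linear maps that preserve these cones after tensoring with any identity. The resulting theory satisfies Axioms~1, 2 and~5. If $S$ has at most one element, it also satisfies Axiom~3, because a nonnegative functional becomes a quantum effect once the $n_j$ are fixed.
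\end{example}

\section{The linear representation}
\label{sec:linear}

From now on, $\T$ is a probabilistic theory that satisfies Axioms~1 and~2. The results of this section are standard; we include proofs to fix the setting. Let $P_A$ be the closure in $V_A$ of the set of states.

\begin{proposition}
\label{prop:linear}
The assignment $A\mapsto V_A$ is a faithful, sum-preserving, strong symmetric monoidal functor to finite-dimensional real vector spaces. The effects span the dual space $V_A^*$, and $P_A$ is a non-zero proper cone.
\end{proposition}

\begin{proof}
Morphisms act on states by composition, and so act linearly on their differences. This action is faithful because $I$ is a separator. In particular $V_A\neq0$. The effects separate the points of $V_A$, so they span $V_A^*$. As they are nonnegative on $P_A$, this cone contains no line.

Tensoring states gives a natural map $\mu\colon V_A\otimes V_B\to V_{A\otimes B}$ that respects associators, unitors and symmetries. It is injective because the functionals $(d\otimes e)\mu$, for effects $d$ and $e$, span the dual of its domain. By faithfulness, $V_A^*$ is the space of formal differences of effects, so tensoring effects gives a linear map $V_A^*\otimes V_B^*\to V_{A\otimes B}^*$. By Axiom~1 its image separates points, so it is surjective. Comparing dimensions shows that $\mu$ is invertible.
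\end{proof}

We identify morphisms with linear maps, and $V_{A\otimes B}$ with $V_A\otimes V_B$.

\begin{lemma}
\label{lem:cones}
Let $x\in P_A$ and $y\in P_B$.
\begin{enumerate}
\item If $x$ and $y$ are interior points, then $x\otimes y$ is an interior point of $P_{A\otimes B}$.
\item If $x$ and $y$ are pure, then $x\otimes y$ is pure in $P_{A\otimes B}$.
\item Under Axiom~3, every element of $P_A$ is a state, and every linear functional that is nonnegative on $P_A$ is an effect.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(1), every product of states is dominated by a multiple of $x\otimes y$. A functional that is nonnegative on $P_{A\otimes B}$ and vanishes at $x\otimes y$ thus vanishes on all products, and is zero.

For~(2), suppose that $w$ and $x\otimes y-w$ lie in $P_{A\otimes B}$. For each effect $e$ on $B$, both $(1\otimes e)w$ and $(ey)x-(1\otimes e)w$ lie in $P_A$, so $(1\otimes e)w$ is a multiple of $x$. Hence $w\in x\otimes V_B$. Likewise $w\in V_A\otimes y$.

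For~(3), such elements and functionals define the additive maps in Axiom~3.
\end{proof}

\section{The Lie algebra of filters}
\label{sec:filters}

Call a linear map $f\colon V_A\to V_{A'}$ \emph{admissible} if $(f\otimes1)P_{A\otimes B}\subseteq P_{A'\otimes B}$ for every object $B$. Morphisms are admissible, and admissible maps are closed under composition, tensor products, nonnegative linear combinations and limits.

A \emph{filter} on $A$ is an admissible map $V_A\to V_A$ with an admissible inverse. The filters form a closed subgroup of $\GL(V_A)$. Let $G_A$ be its identity component and
\[
  \fl_A=\{a\in\End(V_A)\mid\exp(\tau a)\text{ is admissible for all }\tau\in\R\}
\]
its Lie algebra. Then $1\in\fl_A$, and $G_A$ contains every reachable automorphism. In $\CPM$, the elements of $\fl_H$ are the maps $x\mapsto kx+xk^\dagger$.

The following proposition needs nothing beyond Axioms~1 and~2.

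\begin{proposition}
\label{prop:sandwich}
For all objects $A$ and $B$,
\[
  \fl_A\otimes 1+1\otimes\fl_B\subseteq\fl_{A\otimes B}\subseteq\fl_A\otimes\fl_B.
\]
\end{proposition}

Its proof rests on a way of producing filters from maps that are merely admissible.

\begin{lemma}
\label{lem:tangent}
Let $f(\tau)\colon V_A\to V_A$ be admissible for each $\tau\in\R$. If $f(0)=1$ and $f$ is differentiable at $0$, then $f'(0)\in\fl_A$.
\end{lemma}

\begin{proof}
For each real $\tau$, the admissible maps $f(\tau/n)^n$ converge to $\exp(\tau f'(0))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sandwich}]
The first inclusion holds because admissible maps are closed under tensor products. For the second, let $X\in\fl_{A\otimes B}$. For a state $y$ and an effect $e$ of $B$, put
\[
  X_{e,y}=(1\otimes e)X(1\otimes y)\in\End(V_A).
\]
If $ey>0$, then Lemma~\ref{lem:tangent}, applied to $f(\tau)=(ey)^{-1}(1\otimes e)\exp(\tau X)(1\otimes y)$, shows that $X_{e,y}\in\fl_A$. In general, choose a state $z$ and an effect $d$ with $dz>0$. Then
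\[
  X_{e,y}=X_{e+d,\,y+z}-X_{e+d,\,z}-X_{d,\,y+z}+X_{d,z}\in\fl_A.
\]
States span $V_B$ and effects span $V_B^*$, so $X\in\fl_A\otimes\End(V_B)$. By symmetry, also $X\in\End(V_A)\otimes\fl_B$. These two spaces intersect in $\fl_A\otimes\fl_B$.
\end{proof}

Axioms~4, 4$'$ and~5 have a common consequence, which is all that we use until the end of Section~\ref{sec:complex}.

\begin{definition}
An object $A$ is \emph{ergodic} if every $\fl_A$-invariant subspace of $V_A$ that contains a non-zero point of $P_A$ contains an interior point of $P_A$.
\end{definition}

\begin{proposition}
\label{prop:ergodic}
Each of Axioms~4, 4$'$ and~5 implies that all objects are ergodic.
\end{proposition}

\begin{lemma}
\label{lem:swap}
Each of Axioms~4 and~4$'$ implies that $\sigma_A\in G_{A\otimes A}$.
\end{lemma}

\begin{proof}
This is immediate for Axiom~4$'$. Under Axiom~4, choose automorphisms $r_k$ with $r_0=\sigma_A$ and $r_{k+1}^2=r_k$. They commute, and their orders are powers of two. So they are simultaneously diagonalisable over $\C$ with eigenvalues of modulus one, and the closure $R$ of the group they generate is a compact group of filters. Write the number of components of $R$ as $2^km$ with $m$ odd. The order of $r_k$ in the component group divides $2^k$, so $\sigma_A=r_k^{2^k}$ lies in the identity component of $R$.
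\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ergodic}]
Let $W$ be an $\fl_A$-invariant subspace containing a non-zero point of $P_A$. By Proposition~\ref{prop:sandwich}, $W\otimes V_A$ is invariant under $\fl_{A\otimes A}$, and so under $G_{A\otimes A}$. If this group contains $\sigma_A$, then $W\otimes V_A=V_A\otimes W$, and so $W=V_A$.

Now assume Axiom~5. The set
\[
  F=\{x\in P_A\mid w-x\in P_A\text{ for some }w\in W\}
\]
is closed under sums, is $G_A$-invariant, and contains a pure state. It therefore contains all pure states, and equals $P_A$. So some $w\in W$ dominates an interior point of $P_A$, and is then itself interior.
\end{proof}

\begin{proposition}
\label{prop:reductive}
If $A$ is ergodic, then $\fl_A$ is the direct sum of its centre $\fz_A$ and a semisimple ideal, and some interior point $m_A$ of $P_A$ is a common eigenvector of $\fz_A$.
\end{proposition}

Call an operator \emph{elliptic} if it is diagonalisable over $\C$ with eigenvalues in $i\R$.

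\begin{lemma}
\label{lem:elliptic}
If $a\in\fl_A$ annihilates an interior point $m$ of $P_A$, then $a$ is elliptic.
\end{lemma}

\begin{proof}
The group $\exp(\R a)$ preserves $(P_A-m)\cap(m-P_A)$, which is a compact neighbourhood of zero. So this group is bounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reductive}]
Let $\fa$ be an abelian ideal of $\fl_A$. Among the $\fa$-invariant subspaces containing a non-zero point of $P_A$, choose $W$ of least dimension. The span of $W\cap P_A$ is invariant under $\exp\fa$, so $W\cap P_A$ is a proper cone in $W$. A linear map that preserves a non-zero proper cone has an eigenvector in it~\cite{Birkhoff}. For $a\in\fa$ and $\tau\in\R$, the corresponding eigenspace of $\exp(\tau a)$ in $W$ is $\fa$-invariant, and so equals $W$. Hence each $a\in\fa$ acts on $W$ as a real scalar $\lambda(a)$.

In characteristic zero, weight spaces of an ideal are invariant under the whole Lie algebra~\cite[Lemma~9.13]{FH}. By ergodicity, the weight space
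\[
  \{v\in V_A\mid av=\lambda(a)v\text{ for all }a\in\fa\}
\]
thus contains an interior point of $P_A$. By Lemma~\ref{lem:elliptic}, each $a\in\fa$ is diagonalisable over $\C$, and then so is $\ad a$. As $(\ad a)^2\fl_A\subseteq[a,\fa]=0$, the element $a$ is central.

Let $\fr$ be the solvable radical of $\fl_A$. If $\fr$ were not abelian, the last non-zero term of its derived series would be an abelian ideal of $\fl_A$ contained in $[\fr,\fr]$. Its elements would be nilpotent by Lie's theorem and also diagonalisable, which is absurd. So $\fr$ is abelian, and hence equals $\fz_A$. The Levi decomposition gives the first claim, and the case $\fa=\fz_A$ gives the second.
\end{proof}

Thus $\fz_A=\R1\oplus\fz_A^0$, where $\fz_A^0$ consists of commuting elliptic operators that annihilate $m_A$.

\section{Recovering the complex numbers}
\label{sec:complex}

Throughout this section, all objects are assumed to be ergodic. Let $L_A$ and $Z_A$ be the complexifications of $\fl_A$ and $\fz_A$. They consist of operators on $V_A\otimes\C$, and we write $\bar a$ for the complex conjugate of such an operator $a$. The Lie algebra $L_A$ is the direct sum of $Z_A$ and its simple ideals.

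\begin{definition}
Simple ideals $\fs$ of $L_A$ and $\ft$ of $L_B$ \emph{interact} if $\fs\otimes\ft\subseteq L_{A\otimes B}$. A simple ideal is \emph{active} if it interacts with a simple ideal of some $L_B$.
\end{definition}

These interactions account for all filters on a composite.

\begin{proposition}
\label{prop:composite}
For all objects $A$ and $B$,
\[
  L_{A\otimes B}=L_A\otimes1+1\otimes L_B+\sum\fs\otimes\ft,
\]
where the sum is over the interacting pairs of simple ideals of $L_A$ and $L_B$.
\end{proposition}

The point is that the centres do not contribute, and for this we need a lemma.

\begin{lemma}
\label{lem:centre}
The only unital algebra of operators contained in $Z_A$ is $\C1$.
\end{lemma}

\begin{proof}
The elements of $Z_A$ are simultaneously diagonalisable, so such an algebra is spanned by idempotents. Let $p$ be one of them. As $m_A$ is an eigenvector of $p$, we may replace $p$ by $1-p$ if necessary and assume that $pm_A=0$. Then $p+\bar p\in\fl_A$ is elliptic by Lemma~\ref{lem:elliptic}. Its trace is twice the rank of $p$ and lies in $i\R$, so $p=0$.
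\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:composite}]
By Proposition~\ref{prop:sandwich}, $L_{A\otimes B}$ is a submodule of $L_A\otimes L_B$ for the adjoint action of the semisimple Lie algebra $[L_A,L_A]\oplus[L_B,L_B]$. It is therefore the sum of its intersections with the isotypic components
\[
  \fs\otimes\ft,\qquad Z_A\otimes\ft,\qquad\fs\otimes Z_B,\qquad Z_A\otimes Z_B.
\]
Components of the first kind are irreducible, so each is contained in $L_{A\otimes B}$ or meets it trivially.

The intersection with $Z_A\otimes\ft$ is $Y\otimes\ft$ for a subspace $Y\subseteq Z_A$ containing $1$. Let $y,y'\in Y$, and choose $b,b'\in\ft$ that do not commute. Then
\[
  yy'\otimes[b,b']=[y\otimes b,y'\otimes b']\in L_{A\otimes B}\subseteq L_A\otimes L_B.
\]
So $yy'$ lies in $L_A$. It is central there, and hence lies in $Y$. By Lemma~\ref{lem:centre}, $Y=\C1$. Components of the third kind are treated symmetrically.

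The last intersection is spanned by its real elements. Subtracting an element of $\fz_A\otimes1+1\otimes\fz_B$ from one of these leaves an element $X$ of $\fl_{A\otimes B}\cap(\fz_A^0\otimes\fz_B^0)$. The eigenvalues of $X$ are sums of products of two imaginary numbers, so they are real. But $X$ annihilates $m_A\otimes m_B$, so it is elliptic by Lemmas~\ref{lem:cones} and~\ref{lem:elliptic}. Hence $X=0$.
\end{proof}

\begin{proposition}
\label{prop:matrix}
Let $\fs$ be an active ideal of $L_A$. Then
\begin{enumerate}
\item $M_\fs=\C1+\fs$ is closed under composition, and is isomorphic to a full matrix algebra;
\item the conjugate ideal $\bar\fs$ is different from $\fs$.
\end{enumerate}
\end{proposition}

\begin{proof}
For~(1), let $\fs$ interact with $\ft\subseteq L_B$, and choose $b,b'\in\ft$ that do not commute. For each $a\in\fs$,
\[
  a^2\otimes[b,b']=[a\otimes b,a\otimes b']\in L_{A\otimes B}.
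\]
By Proposition~\ref{prop:composite}, $a^2\in\C1+[L_A,L_A]$. As $a^2$ commutes with every simple ideal other than $\fs$, in fact $a^2\in M_\fs$. The identity
\[
  2aa'=(a+a')^2-a^2-a'^2+[a,a']
\]
now shows that $M_\fs$ is an associative algebra. Its Jacobson radical is a Lie ideal consisting of nilpotent operators. The non-zero Lie ideals are $\C1$, $\fs$ and $M_\fs$, so the radical is zero by Engel's theorem. The centre of $M_\fs$ is $\C1$, so it is a full matrix algebra by Wedderburn's theorem.

For~(2), suppose that $\bar\fs=\fs$. The real elements of $M_\fs$ then form a central simple real algebra $M\subseteq\fl_A$ of dimension greater than one. So $M$ is a real matrix algebra of size at least two or a quaternionic matrix algebra. In either case it contains a non-zero idempotent $p$ and an element $j=pjp$ with $j^2=-p$. Both
\[
  p=\lim_{\tau\to\infty}e^{-\tau}\exp(\tau p)
  \qquad\text{and}\qquad
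  -p=p\exp(\pi j)
\]
are admissible. Thus $pP_A\subseteq P_A\cap(-P_A)=0$, and so $p=0$, a contradiction.
\end{proof}

We next compare the matrix algebras belonging to different objects.

\begin{proposition}
\label{prop:classes}
Interaction is an equivalence relation on the active ideals of all objects, and each class contains at most one ideal of each $L_A$. For a class $s$, put $M_A^s=M_\fs$ if $s$ contains an ideal $\fs$ of $L_A$, and $M_A^s=\C1$ otherwise. Let $\fn_A$ be the sum of $Z_A$ and the inactive simple ideals of $L_A$. Then
\[
  M_{A\otimes B}^s=M_A^s\otimes M_B^s
  \qquad\text{and}\qquad
  \fn_{A\otimes B}=\fn_A\otimes1+1\otimes\fn_B.
\]
\end{proposition}

The lemma needed here is used again in Section~\ref{sec:cpm}.

\begin{lemma}
\label{lem:product}
Let $\fs$ and $\ft$ be distinct active ideals of $L_A$, let $a\in\fs$ and $b\in\ft$ be non-zero, and let $w$ be an operator commuting with $\fs$ and $\ft$. Then $ab+w\notin L_A$.
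\end{lemma}

\begin{proof}
Choose $c\in\fs$ and $d\in\ft$ with $[c,a]\neq0$ and $[d,b]\neq0$. Commuting full matrix algebras with a common unit generate their tensor product, so
\[
  [c,[d,ab+w]]=[c,a][d,b]\neq0.
\]
On the other hand, $[c,[d,L_A]]\subseteq[\fs,\ft]=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:classes}]
Permutations of tensor factors are isomorphisms in $\T$, so they carry filters to filters. In particular, interaction is symmetric. Suppose that $\fs\subseteq L_A$ interacts with $\ft\subseteq L_B$, and $\ft$ with $\fu\subseteq L_C$. For $a\in\fs$, $c\in\fu$ and non-commuting $b,b'\in\ft$, the Lie algebra $L_{A\otimes B\otimes C}$ contains
\[
  [a\otimes b\otimes1,\,1\otimes b'\otimes c]=a\otimes[b,b']\otimes c.
\]
Proposition~\ref{prop:sandwich}, applied to $A\otimes C$ and $B$, gives $a\otimes c\in L_{A\otimes C}$. So interaction is transitive, and hence reflexive on active ideals.

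Suppose that $\fs\subseteq L_A$ interacts with distinct ideals $\ft$ and $\ft'$ of $L_B$. For $b\in\ft$, $b'\in\ft'$ and non-commuting $a,a'\in\fs$, we get
\[
  [a,a']\otimes bb'=[a\otimes b,a'\otimes b']\in L_A\otimes L_B.
\]
So $bb'\in L_B$, contrary to Lemma~\ref{lem:product}.

It follows from this and Proposition~\ref{prop:composite} that $L_{A\otimes B}$ is the sum of $Z_A\otimes1+1\otimes Z_B$ and the following simple Lie algebras:
\begin{itemize}
\item $\fs\otimes1+1\otimes\ft+\fs\otimes\ft$, the traceless part of $M_\fs\otimes M_\ft$, for each interacting pair;
\item $\fs\otimes1$, for each $\fs$ that interacts with no ideal of $L_B$;
\item $1\otimes\ft$, for each $\ft$ that interacts with no ideal of $L_A$.
\end{itemize}
All these summands commute with one another, so they are the centre and the simple ideals of $L_{A\otimes B}$.

Let $\fs$ be a simple ideal of $L_A$, and let $\fs'$ be the simple ideal of $L_{A\otimes B}$ containing $\fs\otimes1$. If $\fs'$ interacts with $\fu\subseteq L_C$, then $\fs\otimes1\otimes\fu\subseteq L_{A\otimes B\otimes C}$, so $\fs$ interacts with $\fu$ by Proposition~\ref{prop:sandwich}. Conversely, if $\fs$ interacts with $\fu$, then $L_{A\otimes B\otimes C}$ contains the non-zero subspace $\fs\otimes1\otimes\fu$ of the irreducible module $\fs'\otimes\fu$, and so contains that module. Thus $\fs'$ is active exactly when $\fs$ is, and they then lie in the same class. The same holds for the simple ideals of $L_B$, and both formulas follow.
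\end{proof}

Complex conjugation preserves interaction, so it permutes the classes. It fixes none of them, by Propositions~\ref{prop:matrix} and~\ref{prop:classes}. Choose a set $S$ containing one class from each conjugate pair, and call its elements \emph{species}.

\begin{definition}
A \emph{chart} of $A$ is a linear isomorphism
\[
  V_A\cong N\otimes\bigotimes_{s\in S}\Herm(H^s)
\]
whose complexification identifies each $M_A^s$ with the algebra of left multiplications on the factor $\Herm(H^s)\otimes\C=\End(H^s)$. Here $N$ is a real vector space and the $H^s$ are complex Hilbert spaces, all but finitely many equal to $\C$.
\end{definition}

Vectors $\bigotimes_s\psi_s$ and linear maps $\bigotimes_sk_s$ will be called \emph{split}. Factors equal to $\C$ are ignored in these products.

\begin{proposition}
\label{prop:charts}
Every object has a chart, and the tensor product of charts of $A$ and $B$ is a chart of $A\otimes B$. Moreover:
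\begin{enumerate}
\item In any chart of $A$, there is a connected group $\Gamma_A\subseteq\GL(N)$, containing the positive scalars, such that
\[
  G_A=\{g\otimes\Ad(k)\mid g\in\Gamma_A,\ k\text{ split and invertible}\}.
\]
\item In a product chart, one may take $\Gamma_{A\otimes B}=\{g\otimes g'\mid g\in\Gamma_A,\ g'\in\Gamma_B\}$.
\item The map $1\otimes\Ad(k)$ is admissible for every split operator $k$.
\item The set $D=\{n\in N\mid n\otimes\psi\psi^\dagger\in P_A\}$ is the same for all split unit vectors $\psi$. It is a proper cone in $N$, and $1\otimes\Ad(\psi\psi^\dagger)$ maps $P_A$ onto $D\otimes\psi\psi^\dagger$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose Hilbert spaces $H^s$ and algebra isomorphisms $M_A^s\cong\End(H^s)$, and put $Q=\bigotimes_s\Herm(H^s)$. The algebras $M_A^s$ and their conjugates commute, so the algebra $E$ that they generate is their tensor product. Let $a\in M_A^s$ act on the factor $\End(H^s)$ of $Q\otimes\C$ by $x\mapsto ax$, and let $\bar a$ act by $x\mapsto xa^\dagger$. This is an isomorphism $E\cong\End(Q\otimes\C)$. It respects complex conjugation because $(ax^\dagger)^\dagger=xa^\dagger$. The real elements of $E$ thus make $V_A$ a unital module over $\End(Q)$, and every such module has the form $N\otimes Q$. This gives a chart. Products of charts are charts by Proposition~\ref{prop:classes}.

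The Lie algebra $\fl_A$ is spanned by the real elements of $\fn_A$ and the operators $a+\bar a$ with $a\in M_A^s$. The former commute with $E$, so they act only on $N$; let $\Gamma_A$ be the group generated by their exponentials. The latter satisfy $\exp(a+\bar a)=\Ad(\exp a)$. This proves~(1), and~(2) follows from Proposition~\ref{prop:classes}. Invertible operators are dense, which gives~(3).

By~(3), the set $D$ does not depend on $\psi$, and the idempotent $1\otimes\Ad(\psi\psi^\dagger)$ preserves $P_A$. The image of this idempotent is $N\otimes\psi\psi^\dagger$, so it maps $P_A$ onto $D\otimes\psi\psi^\dagger$. Hence $D$ spans $N$. It inherits the other properties of a proper cone from $P_A$.
\end{proof}

\section{Pure states}
\label{sec:pure}

In this section $\T$ satisfies Axioms~1, 2 and~5. All objects are then ergodic, and the pure states of $A$ form a single orbit of $G_A$. As we know this group, it is enough to find one pure state.

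\begin{lemma}
\label{lem:face}
In any chart of $A$, and for any split unit vector $\psi$, the cone $D\otimes\psi\psi^\dagger$ is a face of $P_A$.
\end{lemma}

\begin{proof}
Let $x,y\in P_A$ with $x+y\in D\otimes\psi\psi^\dagger$. Fix $s\in S$, let $p$ be the projection of $H^s$ onto the line through $\psi_s$, and put $q=1-p$. We let these act on the factor indexed by $s$. The vectors $qxq$ and $qyq$ lie in $P_A$ and sum to zero, so $qxq=0$. For every real $\tau$, the cone $P_A$ therefore contains
\[
  \Ad(p+\tau q)x=pxp+\tau(pxq+qxp).
\]
A proper cone contains no affine line, so $pxq+qxp=0$ and $x=pxp$. This holds for every $s$, and so $x\in D\otimes\psi\psi^\dagger$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Choose a chart for each object $A$, with data $N_A$, $D_A$ and $H_A^s$. By Lemma~\ref{lem:face}, the vector $n\otimes\psi\psi^\dagger$ is a pure state exactly when $n$ is pure in $D_A$. The pure states form one orbit of $G_A$, so Proposition~\ref{prop:charts}(1) shows that the pure elements of $D_A$ form one orbit of $\Gamma_A$. This proves~(1) and~(3).

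By Lemma~\ref{lem:cones}, a tensor product of such pure states of $A_1,\dots,A_k$ is a pure state of $A_1\otimes\dots\otimes A_k$. By Proposition~\ref{prop:charts}(1) and~(2), its orbit is the set described in part~(2) of the theorem.

Now assume Axiom~3, and suppose that there are two distinct species. Tensoring two objects, we find an object $A$ for which two of the spaces $H^s_A$ have dimension at least two. So there is a vector $\varphi\in\bigotimes_sH_A^s$ that is not split. Choose a pure $n\in D_A$ and a functional $f$, nonnegative on $D_A$, with $f(n)=1$. The functional $e(n'\otimes x)=f(n')\,\varphi^\dagger x\varphi$ is nonnegative on all pure states, so it is an effect.

Choose an orthonormal basis $\ket{i}$ of each $H_A^s$, and put $\Omega_s=\sum_i\ket{ii}$. By~(2), the vector $n\otimes n\otimes\bigotimes_s\Omega_s\Omega_s^\dagger$ is a state of $A\otimes A$. Applying $e\otimes1$ to it gives the state $n\otimes\bar\varphi\bar\varphi^\dagger$ of $A$, where the bar conjugates coordinates. Write this state as a sum of pure states and apply $f\otimes1$. This expresses the rank-one operator $\bar\varphi\bar\varphi^\dagger$ as a sum of operators $\psi\psi^\dagger$ with $\psi$ split. Each $\psi$ is then a multiple of $\bar\varphi$, so $\varphi$ is split, a contradiction.
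\end{proof}

In particular, such theories cannot violate a Bell inequality by more than quantum theory does.

\begin{corollary}
Assume Axioms~1, 2, 3 and~5. Let $x$ be a state of $A_1\otimes\dots\otimes A_k$. For each $j$, let $(e^j_{q,r})$ be a finite family of effects on $A_j$ such that $u_j=\sum_re^j_{q,r}$ does not depend on $q$, and suppose that $(u_1\otimes\dots\otimes u_k)x=1$. Then the probabilities
\[
  (e^1_{q_1,r_1}\otimes\dots\otimes e^k_{q_k,r_k})\,x
\]
arise from local measurements on a finite-dimensional quantum state.
\end{corollary}

\begin{proof}
Quantum correlations form a convex set, so we may assume that $x$ is a pure state $n_1\otimes\dots\otimes n_k\otimes\psi\psi^\dagger$. There is at most one species, so $e^j_{q,r}(n_j\otimes-)$ is given by a positive operator $E^j_{q,r}$. Put $U_j=\sum_rE^j_{q,r}$. The measurements $U_j^{-1/2}E^j_{q,r}U_j^{-1/2}$ on the ranges of the $U_j$, applied to the unit vector $(U_1\otimes\dots\otimes U_k)^{1/2}\psi$, give the same probabilities.
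\end{proof}

\section{Characterising \texorpdfstring{$\CPM$}{CPM}}
\label{sec:cpm}

In this section $\T$ satisfies Axioms~1--3 and one of Axioms~4 and~4$'$. Again all objects are ergodic. We first remove the inert factor.

\begin{lemma}
In every chart, $N$ is one-dimensional.
\end{lemma}

\begin{proof}
In the product chart of $A\otimes A$, the symmetry $\sigma_A$ is the tensor product of the flips of the individual factors. By Lemma~\ref{lem:swap} and Proposition~\ref{prop:charts}, the flip of $N\otimes N$ is thus of the form $g\otimes g'$. For non-zero $n\in N$ this gives $N\otimes n=gn\otimes N$, so $\dim N=1$.
\end{proof}

From now on we use only charts with $N=\R$ and $D=\R_+$; products of such charts are of the same kind. Thus $V_A=\Herm(\bigotimes_sH_A^s)$. By Proposition~\ref{prop:charts}(4) and Lemma~\ref{lem:cones}(3), each split vector $\psi$ gives a state $\psi\psi^\dagger$ and an effect $x\mapsto\psi^\dagger x\psi$.

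\begin{proposition}
\label{prop:one}
There is at most one species.
\end{proposition}

Without Axiom~5 we do not know the pure states, so the argument of Section~\ref{sec:pure} is unavailable. We show instead that Axiom~3 produces entanglement between two species, that this entanglement can be distilled, and that the result would contradict Lemma~\ref{lem:product}. The distillation step is the recurrence protocol of Bennett et al.~\cite{BBPSSW}. M\"uller-Hermes, Reeb and Wolf~\cite{MRW} used distillation in a similar way to constrain maps whose tensor powers are all positive.

\begin{lemma}
\label{lem:local}
For every split linear map $k\colon\bigotimes_sH_A^s\to\bigotimes_sH_B^s$, the map $\Ad(k)\colon V_A\to V_B$ is admissible.
\end{lemma}

\begin{proof}
Choose split unit vectors $\varphi$ for $A$ and $\psi$ for $B$. In the product chart of $A\otimes B$, the operator $l(\xi\otimes\eta)=(\psi^\dagger\eta)\,\varphi\otimes k\xi$ is split. The map $\Ad(k)$ is obtained by tensoring with the state $\psi\psi^\dagger$, applying $\Ad(l)$, and then applying the effect given by $\varphi$ to the first factor.
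\end{proof}

For the next two lemmas, suppose that $s$ and $t$ are distinct species. Tensoring two objects, choose $A$ such that $H_A^s$ and $H_A^t$ have dimension at least two. Fix an orthonormal basis $\ket0,\ket1,\dots$ of each $H_A^r$. Let
\[
  v\colon\C^2\otimes\C^2\to\bigotimes_{r\in S}H_A^r
\]
send $\ket{ij}$ to the split vector with factor $\ket i$ at $s$, factor $\ket j$ at $t$, and factor $\ket0$ elsewhere. Put
\[
  K=\{\rho\in\Herm(\C^2\otimes\C^2)\mid v\rho v^\dagger\in P_A\}
  \qquad\text{and}\qquad
  \Phi=\ket{00}+\ket{11}.
\]
The closed convex cone $K$ contains the identity matrix and is invariant under all maps $\Ad(k\otimes l)$. It contains $v^\dagger xv$ for each $x\in P_A$, because $vv^\dagger$ is split. Its elements are nonnegative on product vectors, so its non-zero elements have positive trace.

\begin{lemma}
\label{lem:nobell}
The cone $K$ does not contain $\Phi\Phi^\dagger$, and it contains some $\rho$ with $\Phi^\dagger\rho\Phi<0$.
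\end{lemma}

\begin{proof}
Let $a$ and $b$ be non-zero traceless operators on $H_A^s$ and $H_A^t$, extended by the identity to $\bigotimes_rH_A^r$. We show that if either claim fails, then $\Ad(1+\tau ab)$ is admissible for every real $\tau$.

Define $k_r\colon H_A^r\otimes H_A^r\to H_A^r$ by
\[
  k_s=1\otimes\bra0+a\otimes\bra1,\qquad
  k_t=1\otimes\bra0+\tau b\otimes\bra1,
\]
and $k_r=1\otimes\bra0$ for all other $r$. With $k=\bigotimes_rk_r$, we have $k(\xi\otimes v\Phi)=(1+\tau ab)\xi$. If $\Phi\Phi^\dagger\in K$, then tensoring with the state $v\Phi\Phi^\dagger v^\dagger$ and applying $\Ad(k)$ is admissible by Lemma~\ref{lem:local}. This composite is $\Ad(1+\tau ab)$.

If instead $\Phi^\dagger\rho\Phi\geq0$ for all $\rho\in K$, then $x\mapsto\Phi^\dagger v^\dagger xv\Phi$ is nonnegative on $P_A$, and so is an effect by Axiom~3. Define $k_r\colon H_A^r\to H_A^r\otimes H_A^r$ by the same formulas, with kets in place of bras. Applying $\Ad(k)$, and then this effect on the second copy of $A$, again gives $\Ad(1+\tau ab)$.

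By Lemma~\ref{lem:tangent}, in either case $\fl_A$ contains the map $x\mapsto abx+x(ab)^\dagger$. If we regard $a$ and $b$ as elements of the active ideals in $M_A^s$ and $M_A^t$, this map is $ab+\bar a\bar b$. The second term commutes with both ideals, so this contradicts Lemma~\ref{lem:product}.
\end{proof}

\begin{lemma}
\label{lem:distil}
If some $\rho\in K$ satisfies $\Phi^\dagger\rho\Phi>\tr\rho$, then $\Phi\Phi^\dagger\in K$.
\end{lemma}

\begin{proof}
Put $\rho_\lambda=\frac{1-\lambda}{4}1+\frac\lambda2\Phi\Phi^\dagger$, so that $\tr\rho_\lambda=1$ and $\Phi^\dagger\rho_\lambda\Phi=(1+3\lambda)/2$. The average of $\Ad(u\otimes\bar u)$ over the unitaries $u$ on $\C^2$ is the orthogonal projection onto the span of $1$ and $\Phi\Phi^\dagger$, and it preserves $K$. So for each non-zero $\rho\in K$, the cone $K$ contains the matrix $\rho_\lambda$ determined by
\begin{equation}
\label{eq:twirl}
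  \frac{1+3\lambda}{2}=\frac{\Phi^\dagger\rho\Phi}{\tr\rho}.
\end{equation}
As $\rho_0\in K$, the set of $\lambda\in[0,1]$ with $\rho_\lambda\in K$ is a closed interval $[0,\mu]$. By hypothesis, $\mu>1/3$.

The cone $K$ is closed under entrywise products. Indeed, for $\rho,\rho'\in K$, the vector $v\rho v^\dagger\otimes v\rho'v^\dagger$ lies in $P_{A\otimes A}$, and we may apply Lemma~\ref{lem:local} with $k_r=\sum_i\ket i\bra{ii}$. The entrywise square $\rho$ of $4\rho_\mu$ satisfies
\[
  \tr\rho=4(1+\mu^2)
  \qquad\text{and}\qquad
  \Phi^\dagger\rho\Phi=2(1+\mu)^2+8\mu^2.
\]
By~\eqref{eq:twirl}, $K$ contains $\rho_\lambda$ for
\[
  \lambda=\frac{2\mu+4\mu^2}{3(1+\mu^2)}=\mu+\frac{\mu(3\mu-1)(1-\mu)}{3(1+\mu^2)}.
\]
If $\mu<1$, then $\lambda>\mu$, which by convexity contradicts the choice of $\mu$. So $\mu=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Suppose that $s\neq t$, and keep the notation above. Lemma~\ref{lem:nobell} holds for every choice of the set $S$ of representatives, so we may apply it with $t$ replaced by its conjugate class. Transposition on $\Herm(H_A^t)$ exchanges left and right multiplications and preserves rank-one projections. Composing our chart with it therefore gives a chart for this new choice, in which $K$ is replaced by its partial transpose.

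The partial transpose of $\Phi\Phi^\dagger$ is $1-\Psi\Psi^\dagger$, where $\Psi=\ket{01}-\ket{10}$. So the second claim of Lemma~\ref{lem:nobell}, read in the original chart, gives $\rho\in K$ with $\Psi^\dagger\rho\Psi>\tr\rho$. Now $\Psi=(1\otimes u)\Phi$ for a unitary $u$, and Lemma~\ref{lem:distil} applies to $\Ad(1\otimes u^\dagger)\rho$. Hence $\Phi\Phi^\dagger\in K$, contrary to the first claim of Lemma~\ref{lem:nobell}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement~(1) implies~(2) and~(3) by Lemma~\ref{lem:sound}. Assume~(2) or~(3). By Proposition~\ref{prop:one}, a chart is an isomorphism $V_A\cong\Herm(H_A)$, and every vector of $H_A$ is split. So $P_A$ contains every $\psi\psi^\dagger$, and every functional $x\mapsto\psi^\dagger x\psi$ is nonnegative on it. Hence, in every chart, $P_A$ is the cone of positive operators. By Lemma~\ref{lem:cones}(3), every positive operator gives both a state and an effect.

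Take any charts of $A$ and $B$. Choose an orthonormal basis of $H_A$ and put $\Omega=\sum_i\ket{ii}$. In the product chart of $A\otimes A$, this vector gives a state $\omega$ and an effect $\varepsilon$. By Choi's theorem~\cite{Choi}, a linear map $f\colon\Herm(H_A)\to\Herm(H_B)$ is completely positive exactly when $c_f=(f\otimes1)\omega$ is positive, that is, exactly when $c_f$ is a state of $B\otimes A$. So every morphism $A\to B$ is completely positive. Conversely, if $f$ is completely positive, then the teleportation identity
\[
  f=(1_B\otimes\varepsilon)(c_f\otimes1_A)
\]
exhibits it as a morphism.

Choosing a chart for each object thus gives a full, faithful, sum-preserving functor $\T\to\CPM$ with $A\mapsto H_A$. The structure maps of the functor in Proposition~\ref{prop:linear} become the changes of chart $\Herm(H_A\otimes H_B)\to\Herm(H_{A\otimes B})$ and $\R\to\Herm(H_I)$. These and their inverses represent identity morphisms of $\T$, so they are completely positive by the previous paragraph. They inherit naturality and coherence from Proposition~\ref{prop:linear}. The functor is therefore strong symmetric monoidal, and is an equivalence onto its essential image, a full monoidal subcategory of $\CPM$.
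\end{proof}

\end{document}
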